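\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}{\begin{trivlist}\item[\hskip\labelsep{\bfseries Proof}]}{\hfill$\Box$\end{trivlist}}
\newenvironment{remark}{\begin{trivlist}\item[\hskip\labelsep{\bfseries Remark}]}{\end{trivlist}}
\newenvironment{example}{\begin{trivlist}\item[\hskip\labelsep{\bfseries Example}]}{\end{trivlist}}
\numberwithin{equation}{section}
\def\g{\mathfrak g}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\def\T{\mathbb T}
\def\e{\mathbf e}
\def\eps{\varepsilon}
\def\UL{U_\eps^{\mathrm{res}}(L\g)}
\def\Ug{U_\eps^{\mathrm{res}}(\g)}
\def\Ce{\mathcal C_\eps}

\title{Quantum affine algebras at roots of unity and fusion categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
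\maketitle

\begin{abstract}
Let $\g$ be a complex simple Lie algebra, and let $\eps$ be the root of unity attached to a level $k\geq1$. We prove that the Hernandez--Leclerc subcategories of representations of $\UL$ of level $k$ consist of tilting modules for $\Ug$, and that they admit an exact faithful tensor functor to the fusion category of level $k$. We deduce the conjecture of Kirillov and Kuniba--Nakanishi--Suzuki on quantum dimensions of Kirillov--Reshetikhin modules, in every type and at every level, together with Lee's refinement of it in the fusion ring. We also prove the formula predicted by Mizuno for the exponents of the restricted $T$-system.
\end{abstract}

\section{Introduction}

Hernandez and Leclerc \cite{HL1,HL2} discovered that certain tensor categories of representations of a quantum loop algebra $U_q(L\g)$ have cluster algebras as Grothendieck rings. The first exchange relations are given by the $T$-system of the Kirillov--Reshetikhin modules. Gleitz \cite{G1} studied what happens when $q$ becomes a root of unity $\eps$. For $\g=\mathfrak{sl}_2$, she obtained a generalised cluster algebra, in which the $T$-system keeps its usual form until it reaches the Steinberg module. Extensions to $\mathfrak{sl}_n$ are studied in \cite{Fr,ALL}.

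The Steinberg module has quantum dimension $0$. If we discard it, we are left with a truncated $T$-system, whose terms are the simple objects of the fusion category of $\mathfrak{sl}_2$. The same truncation is expected for every $\g$, and it underlies the theory of restricted solid-on-solid models \cite{KNS1}. Its numerical form is a conjecture of Kirillov \cite{Ki} and Kuniba, Nakanishi and Suzuki \cite[Conjecture 14.2]{KNS2}, known as the \emph{KNS conjecture}. It states that the quantum dimensions of the Kirillov--Reshetikhin modules are positive, symmetric and unimodal up to the level, and then vanish.

The difficulty is that these modules are in general highly reducible over $U_q(\g)$, so that their quantum dimensions are long sums of terms of both signs. Lee \cite{L1,L2} proved the conjecture in the classical types, and Gleitz \cite{G2} proved it in type $E_6$, with partial results in types $E_7$ and $E_8$. These proofs use explicit decompositions, and to our knowledge the general case has remained open. Lee \cite{L2} also conjectured stronger positivity and periodicity properties in the fusion ring.

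In this paper, we show that the truncation comes from a tensor functor. For every $\g$, a representation of $\UL$ whose spectral parameters lie in a short enough interval is a tilting module for $\Ug$. This gives an exact faithful tensor functor from the Hernandez--Leclerc category of level $k$ to the fusion category of level $k$ (see Theorem \ref{main}). The conjectures of Kirillov--Kuniba--Nakanishi--Suzuki and of Lee follow in all types (see Theorem \ref{kns}). Moreover, positivity holds for all simple objects of the category, and in particular for all cluster monomials (see Corollary \ref{cluster}).

The proof has two ingredients. The first one is a solution of the $Q$-system by minors of the powers of a single element of an algebraic group (see Section \ref{s2}). In simply-laced type, this description of the Kirillov--Reshetikhin characters is due to Francone and Leclerc \cite{FL1,FL2}; see also \cite{Wi}. We extend it to all types by means of twisted Coxeter elements, and we use it for negative powers. The second one is an induction on simple modules at the root of unity (see Sections \ref{s3} and \ref{s4}).

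Finally, the quantum dimensions form a constant solution of the restricted $T$-system. We compute the spectrum of the linearised system at this solution (see Theorem \ref{exponents}), and obtain the formula conjectured by Mizuno \cite{Mi}.

\section{$Q$-systems and twisted Coxeter elements}\label{s2}

\subsection{The $Q$-system}

Let $\g$ be a complex simple Lie algebra of rank $n$, with vertex set $I$, root system $\Phi$, simple roots $\alpha_i$, fundamental weights $\varpi_i$, weight lattice $P$ and Weyl group $W$. Let $\theta$ be the highest root and $\rho=\sum_i\varpi_i$. We normalise the invariant form by $(\theta,\theta)=2$. Let $r\in\{1,2,3\}$ be the lacing number and $h^\vee$ the dual Coxeter number. Put
\[
d_\alpha=\frac{r(\alpha,\alpha)}2,\qquad d_i=d_{\alpha_i},\qquad H=rh^\vee,\qquad h_i=H/d_i .
\]
The simple coroots and fundamental coweights are $\alpha_i^\vee=(r/d_i)\alpha_i$ and $\varpi_i^\vee=(r/d_i)\varpi_i$. Define $i^*$ by $\varpi_{i^*}=-w_0\varpi_i$. We regard the Weyl characters $\chi_\lambda$ as functions on the torus $\T=\mathrm{Hom}(P,\C^*)$.

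The \emph{$Q$-system} is the system of equations $Q^{(i)}_0=1$ and
\begin{equation}\label{Qsys}
\bigl(Q^{(i)}_m\bigr)^2=Q^{(i)}_{m-1}Q^{(i)}_{m+1}+\prod_{i'\sim i}Q^{(i,i')}_m\qquad(i\in I,\ m\geq1),
\end{equation}
where $i'$ runs over the neighbours of $i$, and
\[
Q^{(i,i')}_m=Q^{(i')}_{md_i/d_{i'}}\ \text{ if }d_{i'}\leq d_i,\qquad
Q^{(i,i')}_m=\prod_{s=0}^{r-1}Q^{(i')}_{\lfloor(m+s)/r\rfloor}\ \text{ if }d_{i'}>d_i.
\]
Consider two solutions in an integral domain, with the same terms $Q_1^{(i)}$. If one of them has no zero term, then they are equal, by induction on $d_i(m-1)$.

\subsection{Unfolding}

Let $\tilde G$ be a simply connected group of simply-laced type, with a pinned automorphism $\sigma$ of order $r$, chosen as follows. If $r=1$, the Lie algebra of $\tilde G$ is $\g$. If $\g$ has type $B_n,C_n,F_4,G_2$, then $\tilde G$ has type $A_{2n-1},D_{n+1},E_6,D_4$ respectively. We use tildes for the objects attached to $\tilde G$, and the letter $j$ for its vertices. The group $\tilde G$ has $nH$ roots.

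The set $I$ is the set of $\sigma$-orbits in $\tilde I$, and the orbit $i$ has $d_i$ elements. We have $P=\tilde P^\sigma$, with $\varpi_i=\sum_{j\in i}\tilde\varpi_j$ and $\alpha_i=\sum_{j\in i}\tilde\alpha_j$. More generally, every $\alpha\in\Phi$ is the sum of a $\sigma$-orbit of $d_\alpha$ roots of $\tilde G$. Restriction of characters gives a surjection $\tilde\T\to\T$, written $\tilde t\mapsto t$.

We recall some facts about the coset $\tilde G\sigma\subset\tilde G\rtimes\langle\sigma\rangle$, see \cite{Ja,Mo}. The semisimple part of any $x\in\tilde G\sigma$ is $\tilde G$-conjugate to some $\tilde t\sigma$. We call $t$ the \emph{class} of $x$. It is determined up to $W$ by the identities
\begin{equation}\label{twining}
\mathrm{tr}\bigl(x,\tilde V(\lambda)\bigr)=\chi_\lambda(t)\qquad(\lambda\in P\text{ dominant}),
\end{equation}
where $\sigma$ acts on the simple $\tilde G$-module $\tilde V(\lambda)$ by fixing its highest weight vector. The element $(\tilde t\sigma)^r$ lies in $\tilde\T$, and
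\begin{equation}\label{norm}
\mu\bigl((\tilde t\sigma)^r\bigr)=(\mu+\sigma\mu+\dots+\sigma^{r-1}\mu)(t)\qquad(\mu\in\tilde P).
\end{equation}
The characteristic polynomial of $\mathrm{Ad}(\tilde t\sigma)$ is
\begin{equation}\label{adjoint}
\prod_{i\in I}(X^{d_i}-1)\prod_{\alpha\in\Phi}\bigl(X^{d_\alpha}-\alpha(t)\bigr),
\end{equation}
the first product coming from the Cartan subalgebra. Suppose that $t$ is \emph{regular}, that is, $\alpha(t)\neq1$ for all $\alpha\in\Phi$. Then the connected centraliser of $\tilde t\sigma$ is a torus. Hence every element of class $t$ is semisimple, and conjugate to some such $\tilde t\sigma$.

\begin{lemma}\label{word}
There is a sequence $(j_p)_{p\in\Z}$ in $\tilde I$ with the following properties.
\begin{enumerate}
\item[(i)] The vertices $j_1,\dots,j_n$ represent the $\sigma$-orbits, and $j_{p+n}=\sigma(j_p)$.
\item[(ii)] If $n$ divides $p$, then $(j_{p+1},\dots,j_{p+nH/2})$ and $(j_{p-nH/2+1},\dots,j_p)$ are reduced words for the longest element $\tilde w_0$.
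\item[(iii)] Let $c=s_{j_1}\cdots s_{j_n}$. For $0<p<H$, the element $(c\sigma)^p$ fixes none of the weights $\tilde\varpi_j$.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct $c$ satisfying (i) and (ii), such that $c\sigma$ has an eigenvector $\xi$ with eigenvalue $\exp(2\pi\sqrt{-1}/H)$ whose real part is in the open dominant chamber. Then (iii) follows, because $\tilde\varpi_j(\xi)\neq0$. If $r=1$, a bipartite Coxeter element has these properties \cite[Ch.~V, \S6]{Bo}.

If $r>1$, then $H$ is even. By \cite[\S7]{Sp}, a twisted Coxeter element has no nonzero fixed vector, and has a regular eigenvector $\xi$ for the above eigenvalue. After rescaling $\xi$ and conjugating by $\tilde W$, we obtain an element $c\sigma$ for which $\mathrm{Re}\,\xi$ is regular dominant. For $0\leq\phi\leq\pi$, the path $\mathrm{Re}(e^{\sqrt{-1}\phi}\xi)$ crosses each of the $nH/2$ reflecting hyperplanes exactly once. The element $c\sigma$ translates $\phi$ by $2\pi/H$. Therefore $c\,\sigma(c)\cdots\sigma^{p-1}(c)$ has length $np$ for $p\leq H/2$, which gives (ii). In particular $c$ has length $n$. Its reduced words meet every orbit $i$, since $c\sigma$ does not fix $\varpi_i$. This gives (i).
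\end{proof}

We fix such a sequence. A \emph{period} is an interval $\{p+1,\dots,p+n\}$ with $p\in n\Z$. A vertex $j\in i$ occurs exactly once in any $nd_i$ consecutive positions.

\subsection{Generalised minors}

Let $\varphi_j:SL_2\to\tilde G$ be the homomorphisms given by the pinning, and put
\[
y_j(a)=\varphi_j\begin{pmatrix}a&-1\\1&0\end{pmatrix},\qquad\dot s_j=y_j(0).
\]
Let $V_j$ be the fundamental representation of $\tilde G$, with highest weight vector $v_j$ and dual coordinate $v_j^*$. Put $\Delta_j(g)=v_j^*(gv_j)$. This function is invariant under left multiplication by $\tilde U^-$ and right multiplication by $\tilde U^+$, where $\tilde U^\pm$ are the maximal unipotent subgroups.

Let $(a_p)_{p\in\Z}$ be elements of a commutative $\C$-algebra. Write $y_p=y_{j_p}(a_p)$, and let $y_\Lambda$ be the ordered product of the $y_p$ over a finite interval $\Lambda\subset\Z$.

A \emph{$j$-segment} is a finite set $S$ of consecutive elements of $\{p:j_p=j\}$. If $S$ has first element $p$ and last element $p'$, we put $T(S)=\Delta_j(y_{[p,p']})$, and we put $T(\emptyset)=1$. Thus $T(\{p\})=a_p$. For $j'\neq j$, the element $y_{j'}(a)$ fixes $v_j$ and $v_j^*$. Hence, for every interval $\Lambda$,
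\begin{equation}\label{window}
\Delta_j(y_\Lambda)=T(\{p\in\Lambda:j_p=j\}).
\end{equation}

\begin{lemma}\label{Tsys}
Let $S$ be a $j$-segment with first element $p$ and last element $p'>p$. Let $S_{j'}$ be the set of positions of $j'$ between $p$ and $p'$. Then
\begin{equation}\label{eqT}
T(S\setminus p)\,T(S\setminus p')=T(S)\,T(S\setminus\{p,p'\})+\prod_{j'\sim j}T(S_{j'}).
\end{equation}
\end{lemma}

\begin{proof}
Let $g=y_{[p+1,p'-1]}$, and let $A,B,C,D$ be the values of $\Delta_j$ at $g$, $g\dot s_j$, $\dot s_j^{-1}g$, $\dot s_j^{-1}g\dot s_j$. By \cite[Theorem 1.17]{FZ}, we have $AD-BC=\prod_{j'\sim j}\Delta_{j'}(g)$. Put $a=a_p$ and $a'=a_{p'}$. Since $y_{p'}v_j=a'v_j+\dot s_jv_j$ and $v_j^*\circ y_p=av_j^*-v_j^*\circ\dot s_j^{-1}$, we get
\[
T(S\setminus p)=a'A+B,\qquad T(S\setminus p')=aA-C,\qquad T(S)=aa'A+aB-a'C-D.
\]
Moreover $T(S\setminus\{p,p'\})=A$. The identity follows.
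\end{proof}

Let $\dot w_0$ be the product of the $\dot s_j$ along a reduced word for $\tilde w_0$. The element $\dot w_0^2$ is central and $\sigma$-invariant, and its square is $1$. It acts on $V_j$, for $j\in i$, by a sign $\eta_i$.

\begin{lemma}\label{inverse}
Let $j\in i$, and let $\Lambda$ be a union of $p$ consecutive periods, where $d_i$ divides $p$.
\begin{enumerate}
\item[(i)] If $0<p<H$, then $\Delta_j(y_\Lambda^{-1})=0$.
\item[(ii)] If $p\geq H$, then $\Delta_j(y_\Lambda^{-1})=\eta_i\Delta_{j^*}(y_{\Lambda'})$, where $\Lambda'$ is obtained by removing $nH/2$ elements from each end of $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
We can write $y_j(a)=u^+\dot s_j=\dot s_ju^-$, where $u^\pm$ lies in the root subgroup of $\pm\tilde\alpha_j$. Consequently, if an interval $\Lambda_1$ carries a reduced word, and $\dot w_1$ is the corresponding product of the $\dot s_j$, then
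\begin{equation}\label{cells}
y_{\Lambda_1}^{-1}\in\dot w_1^{-1}\tilde U^+\cap\tilde U^-\dot w_1^{-1}.
\end{equation}
In case (i), Lemma \ref{word}(ii) allows us to split $\Lambda$ into two intervals which carry reduced words. By \eqref{cells}, we get $\Delta_j(y_\Lambda^{-1})=\Delta_j(\dot w^{-1})$, where $\dot w$ is the product of the $\dot s_{j_p}$ over $\Lambda$. The image of $\dot w$ in $\tilde W$ is conjugate to $(c\sigma)^p\sigma^{-p}$ by a power of $\sigma$. It does not fix $\tilde\varpi_j$, by Lemma \ref{word}(iii). Hence $\Delta_j(\dot w^{-1})=0$.

In case (ii), we apply \eqref{cells} to the two ends of $\Lambda$, and get
\[
\Delta_j(y_\Lambda^{-1})=\Delta_j(\dot w_0^{-1}y_{\Lambda'}^{-1}\dot w_0^{-1})=\eta_i\Delta_j(\dot w_0y_{\Lambda'}^{-1}\dot w_0^{-1}).
\]
The last minor is the diagonal coefficient of $y_{\Lambda'}^{-1}$ at the lowest weight vector of $V_j$. Since $V_j^*\cong V_{j^*}$, it equals $\Delta_{j^*}(y_{\Lambda'})$.
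\end{proof}

\subsection{A solution of the $Q$-system}\label{s24}

Let $\mathbf a=(a_i)_{i\in I}$, and take $a_p=a_i$ whenever $j_p\in i$. Then $y_{p+n}=\sigma(y_p)$. Put
\[
x(\mathbf a)=y_1\cdots y_n\,\sigma,\qquad\text{so that}\qquad x(\mathbf a)^p=y_{[1,np]}\,\sigma^p\quad(p\geq0).
\]
These elements form the twisted version \cite{Mo} of Steinberg's section \cite{St}. The element $\sigma$ acts on $\bigoplus_{j\in i}V_j$ by permuting the $v_j$. For $j\in i$, define
\[
Q^{(i)}_m(\mathbf a)=v_j^*\bigl(x(\mathbf a)^{d_im}v_j\bigr)\qquad(m\in\Z).
\]

\begin{proposition}\label{Qminors}
These polynomials do not depend on $j\in i$. For $m\geq0$, they solve the $Q$-system, with $Q_1^{(i)}(\mathbf a)=a_i$. Moreover,
\begin{equation}\label{negative}
Q^{(i)}_{-m}(\mathbf a)=0\quad(0<m<h_i),\qquad Q^{(i)}_{-h_i-m}(\mathbf a)=\eta_iQ^{(i^*)}_m(\mathbf a)\quad(m\geq0).
\end{equation}
\end{proposition}

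\begin{proof}
Translation by $n$ and \eqref{window} show that $T(S)=Q^{(i)}_m(\mathbf a)$ for every $j\in i$ and every $j$-segment $S$ with $m$ elements. Apply Lemma \ref{Tsys} with $|S|=m+1$. An orbit $i'\sim i$ occurs $d_im$ times between $p$ and $p'$, and its vertices occur in cyclic order. If $d_{i'}\leq d_i$, then $j$ has one neighbour in $i'$, and it occurs $md_i/d_{i'}$ times. Otherwise all the $r$ vertices of $i'$ are neighbours of $j$, and their numbers of occurrences are the $\lfloor(m+s)/r\rfloor$. This gives \eqref{Qsys}.

For $m>0$, we have $Q^{(i)}_{-m}(\mathbf a)=\Delta_j(y_{[1,nd_im]}^{-1})$. Hence \eqref{negative} follows from Lemma \ref{inverse} and \eqref{window}.
\end{proof}

\section{Representations of quantum affine algebras}\label{s3}

Fix an integer $k\geq1$, the \emph{level}, and put
\[
l=r(k+h^\vee),\qquad\eps=\exp(\pi\sqrt{-1}/l),\qquad k_i=rk/d_i,\qquad l_i=l/d_i=k_i+h_i.
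\]
All modules are finite-dimensional and of type 1. We write $\e(u)=\exp(2\pi\sqrt{-1}\,u)$.

\subsection{Representations of $U_q(L\g)$}

Let $q$ be an indeterminate. We write $Y_{i,p}$ for the variable $Y_{i,q^p}$ of the theory of $q$-characters, and $L_q(M)$ for the simple module whose highest monomial is the dominant monomial $M$. A monomial is \emph{right-negative at $s$} if $s$ is the largest second index of its variables, and all its variables of second index $s$ have negative exponents. We shall use the following results.

\begin{enumerate}
\item[(Q1)] \cite[\S6]{FM1} The $q$-character of $L_q(Y_{i,p})$ involves only variables $Y_{i',s}$ with $p\leq s\leq p+H$. Each of its monomials other than $Y_{i,p}$ is right-negative at some $s>p$. The left and right duals of $L_q(Y_{i,p})$ are the modules $L_q(Y_{i^*,p\pm H})$.
\item[(Q2)] \cite{Na,He} Consider the \emph{Kirillov--Reshetikhin module}
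\[
W^{(i)}_{m,p}=L_q(Y_{i,p}Y_{i,p+2d_i}\cdots Y_{i,p+2d_i(m-1)}).
\]
Each monomial of its $q$-character other than the highest one is right-negative at some $s\geq p+2d_im$. Its ordinary character $\chi^{(i)}_m\in\Z[P]^W$ does not depend on $p$. The $\chi_m^{(i)}$ solve the $Q$-system. As $m\to\infty$, the normalised character $e^{-m\varpi_i}\chi^{(i)}_m$ converges as a formal power series in the $e^{-\alpha_{i'}}$.
\end{enumerate}

For $t\in\T$, put $\mathbf a(t)=(\chi_1^{(i)}(t))_{i\in I}$. By (Q2) and Proposition \ref{Qminors},
\begin{equation}\label{KRminor}
\chi^{(i)}_m(t)=Q^{(i)}_m(\mathbf a(t))\qquad(m\geq0).
\end{equation}

\begin{proposition}\label{class}
For every $t\in\T$, the class of $x(\mathbf a(t))$ is $t$.
\end{proposition}

\begin{proof}
We first compute the trace of $x(\mathbf a)$ on $\tilde V(\lambda)$, as in \cite{St}. The factor $y_p$ changes weights by multiples of $\tilde\alpha_{j_p}$. So a weight $\mu$ can contribute only through an equality $\mu=\sigma\mu+\sum_{p=1}^nn_p\tilde\alpha_{j_p}$. Applying $1+\sigma+\dots+\sigma^{r-1}$, we see that all $n_p$ vanish, and that $\mu\in P$. The diagonal block of $y_j(a)$ at the weight $\mu$ is zero if $\langle\mu,\tilde\alpha_j^\vee\rangle<0$. Otherwise it is $a^{\langle\mu,\tilde\alpha_j^\vee\rangle}$ times a constant operator. Therefore
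\begin{equation}\label{trace}
\mathrm{tr}\bigl(x(\mathbf a),\tilde V(\lambda)\bigr)=\mathbf a^\lambda+\sum_{\mu<\lambda}c_{\lambda\mu}\mathbf a^\mu,
\end{equation}
where $\mu\in P$ is dominant, $c_{\lambda\mu}\in\C$, and $\mathbf a^\mu=\prod_ia_i^{(\mu,\alpha_i^\vee)}$.

We have to prove \eqref{twining} for $x=x(\mathbf a(t))$. This is an identity of regular functions of $t$. By Zariski density, we may take for $t$ a point of $\T$ over the valued field $\C((z))$, such that $|\alpha_i(t)|>1$ for all $i$. We work in an algebraic closure of this field.

By \eqref{trace}, the trace of $x$ on $\tilde V(\varpi_i)$ lies in $\varpi_i(t)(1+z\C[[z]])$. By Hensel's lemma, the class of $x$ is represented by a point $t'$ with $\varpi_i(t')\in\varpi_i(t)(1+z\C[[z]])$ for all $i$. In particular $|\alpha_i(t')|>1$. It now follows from \eqref{norm} that $\varpi_i(t')$ is a simple eigenvalue of $x^{d_i}$ on $V_j$, for $j\in i$, and that the other eigenvalues have smaller absolute value. By \eqref{KRminor}, the sequence $\chi^{(i)}_m(t)/\varpi_i(t')^m$ converges.

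By (Q2), the sequence $\chi^{(i)}_m(t)/\varpi_i(t)^m$ converges too. The terms of both sequences have absolute value $1$. Hence the powers of $\varpi_i(t)/\varpi_i(t')$ have a nonzero limit, which forces $\varpi_i(t)=\varpi_i(t')$. Thus $t'=t$.
\end{proof}

\subsection{Tilting modules and the fusion ring}\label{s32}

We recall some results on Lusztig's quantum group $\Ug$, see \cite{AP,Pa,Sa}. A module $N$ has a \emph{good filtration} if it has a filtration by duals of Weyl modules. This holds if and only if $\mathrm{Ext}^1(\Delta,N)=0$ for all Weyl modules $\Delta$, and then all the higher extension groups vanish as well. The module $N$ is \emph{tilting} if both $N$ and $N^*$ have good filtrations. Tensor products of tilting modules are tilting, and extensions between tilting modules split.

The quotient of the category of tilting modules by the negligible morphisms is the \emph{fusion category} $\mathcal V_k$. It is a semisimple tensor category, whose simple objects are the Weyl modules with highest weights in
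\[
P_k=\{\lambda\in P\text{ dominant}:(\lambda,\theta)\leq k\}.
\]
For $\lambda\in P_k$, define $t_\lambda\in\T$ by
\[
\mu(t_\lambda)=\e\left(\frac{(\mu,\lambda+\rho)}{k+h^\vee}\right)\qquad(\mu\in P).
\]
These points are regular. The Grothendieck ring $R_k$ of $\mathcal V_k$, called the \emph{fusion ring}, is the quotient of $\Z[P]^W$ by the ideal of functions vanishing at all the $t_\lambda$. The class of a tilting module in $R_k$ is the image of its character. Evaluation at $t_0$ is the \emph{quantum dimension}. It is at least $1$ on the simple objects of $\mathcal V_k$, with equality exactly on the invertible ones.

\begin{proposition}\label{values}
Let $\lambda\in P_k$, and put $\zeta_i(\lambda)=\e((\varpi_i^\vee,\lambda+\rho))$. Then $x(\mathbf a(t_\lambda))^l$ is central in $\tilde G$, and the following identities hold at $t_\lambda$:
\begin{align}
\chi^{(i)}_{m+l_i}&=\zeta_i(\lambda)\,\chi^{(i)}_m&&(m\geq0),\label{periodic}\\
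\chi^{(i)}_m&=0&&(k_i<m<l_i),\label{zeros}\\
\chi^{(i)}_{k_i-m}&=\eta_i\,\zeta_i(\lambda)\,\chi^{(i^*)}_m&&(0\leq m\leq k_i).\label{symmetry}
\end{align}
In particular $\chi^{(i)}_{k_i}(t_0)=\pm1$.
\end{proposition}

\begin{proof}
Since $t_\lambda$ is regular, Proposition \ref{class} shows that $x=x(\mathbf a(t_\lambda))$ is conjugate to some $\tilde t\sigma$ with $t=t_\lambda$. Let $j\in i$. By \eqref{norm}, the values of $\tilde\alpha_j$ and $\tilde\varpi_j$ on $(\tilde t\sigma)^l$ are $\e((\alpha_i^\vee,\lambda+\rho))=1$ and $\zeta_i(\lambda)$. So $x^l$ is central, and acts on $V_j$ by $\zeta_i(\lambda)$. It follows that
\[
Q^{(i)}_{m+l_i}(\mathbf a(t_\lambda))=\zeta_i(\lambda)\,Q^{(i)}_m(\mathbf a(t_\lambda))\qquad\text{for all }m\in\Z.
\]
The three identities now follow from \eqref{negative} and \eqref{KRminor}. Finally, $\zeta_i(0)=\pm1$ because $2\rho$ lies in the root lattice.
\end{proof}

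\subsection{Representations of $\UL$}

Let $\UL$ be the specialisation at $q=\eps$ of the restricted integral form \cite{CP,FM2}. It contains $\Ug$ as a Hopf subalgebra, and has a triangular decomposition $U^-U^0U^+$. Its simple modules $L(M)$ are labelled by dominant monomials, and its modules have $\eps$-characters, which are multiplicative. The second index of $Y_{i,p}$ is now read modulo $2l$. The integral form applied to a highest weight vector of $L_q(M)$ is a lattice. Its specialisation has $L(M)$ as a quotient, and its $\eps$-character is obtained from the $q$-character by putting $q=\eps$ \cite[Theorem 3.2]{FM2}.

Let $\Omega$ be a finite interval of $\Z$. Its \emph{width} is $\max\Omega-\min\Omega$. A dominant monomial is \emph{supported on $\Omega$} if it is a product of variables $Y_{i,p}$ with $p\in\Omega$. Following \cite{HL1}, let $\Ce(\Omega)$ be the full subcategory of $\UL$-modules whose composition factors have highest monomials supported on $\Omega$.

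We say that $\Omega$ is \emph{short} if its width is less than $2rk+H$. This means that the integers from $\min\Omega$ to $\max\Omega+H$ are distinct modulo $2l$.

\begin{lemma}\label{fundamental}
The specialisation of $L_q(Y_{i,p})$ is the simple module $L(Y_{i,p})$, and it is a tilting module for $\Ug$.
\end{lemma}

\begin{proof}
Since $H<2l$, it follows from (Q1) that the $\eps$-character of the specialisation has a single dominant monomial, with multiplicity one. So the specialisation of any lattice is isomorphic to $L(Y_{i,p})$.

Up to a shift of the spectral parameter, which does not affect the action of $\Ug$, a fundamental module has a global basis \cite[Theorem 5.17]{Ka}. It is thus a based $U_q(\g)$-module. The lattice spanned by this basis has a filtration by the standard lattices of simple $U_q(\g)$-modules \cite[\S27.1]{Lu}. Hence $L(Y_{i,p})$ has a filtration by Weyl modules. By (Q1), its dual is again a fundamental module, so it has such a filtration too.
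\end{proof}

\begin{lemma}\label{closed}
If $\Omega$ is short, then $\Ce(\Omega)$ is closed under tensor products. It contains the specialisation of $L_q(M)$ for every $M$ supported on $\Omega$.
\end{lemma}

\begin{proof}
Both $L(M)$ and $L_q(M)$ are composition factors of tensor products of fundamental modules. So it suffices to consider a product $\mu=\mu_1\cdots\mu_e$ of monomials from $q$-characters of modules $L_q(Y_{i,p})$ with $p\in\Omega$, and to show that $\mu$ is supported on $\Omega$ if it is dominant at $q=\eps$.

By (Q1), no two variables of the $\mu_u$ become equal at $q=\eps$, so $\mu$ itself is dominant. All second indices are at least $\min\Omega$. Let $s$ be the largest second index in $\mu_1,\dots,\mu_e$. If $s>\max\Omega$, each $\mu_u$ involving $s$ is right-negative at $s$. Then $\mu$ is right-negative as well, a contradiction.
\end{proof}

\begin{lemma}\label{quotient}
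Let $M\neq1$ be supported on a short interval $\Omega$. Write $M=Y_{i,p}M'$ with $p\in\Omega$ as large as possible. Then $L(M)$ is a quotient of a tensor product of $L(Y_{i,p})$ and $L(M')$.
\end{lemma}

\begin{proof}
Let $N=L(Y_{i,p})$, and let $v$ be a highest weight vector of $L(M')$. Choose the order of the factors, say $N\otimes L(M')$, so that $N\otimes v$ is stable under $U^+$ and $U^0$, and has $\eps$-character $\chi_\eps(N)M'$. Over $\C(q)$, this property follows from the formulas for the coproduct \cite{Da}. It is preserved by specialisation, and by passing to the simple quotient of the second factor.

The subspace $N\otimes v$ generates the tensor product, because $v$ generates $L(M')$ and $\UL$ is a Hopf algebra. By the triangular decomposition, it generates it under $U^-$. So the highest weight vector of a simple quotient lies in the image of $N\otimes v$. The highest monomial of this quotient is therefore $\mu M'$, for some monomial $\mu$ of $\chi_\eps(N)$.

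If $\mu\neq Y_{i,p}$, then $\mu$ contains a negative power of some $Y_{i',s}$ with $p<s\leq p+H$. This variable does not occur in $M'$, since $\Omega$ is short. So $\mu M'$ is not dominant. Hence every simple quotient is isomorphic to $L(M)$.
\end{proof}

\section{The tensor functor from $\Ce(\Omega)$ to the fusion category}\label{s4}

The following is our main result. The Lie algebra $\g$ and the level $k\geq1$ are arbitrary.

\begin{theorem}\label{main}
Let $\Omega$ be an interval of width less than $2rk+H$.
\begin{enumerate}
\item[(i)] Every object of $\Ce(\Omega)$ is a tilting module for $\Ug$.
\item[(ii)] Restriction to $\Ug$, followed by the quotient by negligible morphisms, is an exact tensor functor
\[
F:\Ce(\Omega)\longrightarrow\mathcal V_k.
\]
\item[(iii)] If the width of $\Omega$ is less than $2rk$, then $F$ is faithful.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) Extensions of tilting modules are tilting, so we only need to consider the simple modules $L(M)$. We argue by induction on the height of the highest weight, for all short intervals at once. The trivial module is tilting.

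Let $M\neq1$. Lemma \ref{quotient} gives an exact sequence
\[
0\longrightarrow K\longrightarrow L(Y_{i,p})\otimes L(M')\longrightarrow L(M)\longrightarrow0 .
\]
The middle term is tilting, by Lemma \ref{fundamental} and induction. By Lemma \ref{closed}, the module $K$ lies in $\Ce(\Omega)$. Its weights are lower than the highest weight of $L(M)$, so $K$ is tilting by induction. For every Weyl module $\Delta$, we get an exact sequence of extension groups over $\Ug$:
\[
0=\mathrm{Ext}^1\bigl(\Delta,L(Y_{i,p})\otimes L(M')\bigr)\longrightarrow\mathrm{Ext}^1(\Delta,L(M))\longrightarrow\mathrm{Ext}^2(\Delta,K)=0 .
\]
Hence $L(M)$ has a good filtration.

The dual $L(M)^*$ is simple, and its highest weight has the same height. It is a composition factor of a tensor product of duals of fundamental modules. By (Q1) and Lemma \ref{closed}, it belongs to $\Ce(\Omega')$ for a translate $\Omega'$ of $\Omega$. The same argument shows that $L(M)^*$ has a good filtration. Thus $L(M)$ is tilting.

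(ii) By (i), the functor $F$ is defined, and it is additive and monoidal. Every short exact sequence in $\Ce(\Omega)$ splits over $\Ug$. So $F$ is exact.

(iii) After a shift of the spectral parameter, we may assume that $\Omega=[0,2rk-1]$. Since $F$ is exact, it is enough to show that $F(L(M))\neq0$ for every $M$ supported on $\Omega$.

Consider the modules $W^{(i)}_{k_i,p}$ with $0\leq p<2d_i$. Their highest monomials are supported on $\Omega$, and each variable $Y_{i,s}$ with $s\in\Omega$ occurs in one of them. So there is a tensor product $N$ of specialisations of these modules whose highest monomial is $MM'$, with $M'$ supported on $\Omega$.

By (Q2), each monomial of $W^{(i)}_{k_i,p}$ other than the highest one is right-negative at some $s\geq2rk$. As in the proof of Lemma \ref{closed}, it follows that $\chi_\eps(N)$ has a single dominant monomial, with multiplicity one. Thus $N\cong L(MM')$. By Proposition \ref{values}, the quantum dimension of $N$ is $\pm1$, so $F(N)\neq0$. But $N$ is a subquotient of $L(M)\otimes L(M')$. By (ii), we conclude that $F(L(M))\neq0$.
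\end{proof}

\begin{corollary}\label{cluster}
Let $M$ be supported on an interval of width less than $2rk$. The image in $R_k$ of the character of $L_q(M)$ is a nonzero linear combination of the $\chi_\lambda$, $\lambda\in P_k$, with nonnegative coefficients. In particular, its quantum dimension is at least $1$.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to the specialisation of $L_q(M)$, using Lemma \ref{closed}.
\end{proof}

For simply-laced $\g$, this covers all simple objects of the category $\mathcal C_{k-1}$ of \cite{HL1}. The cluster monomials of its Grothendieck ring are classes of simple objects, see \cite{KKOP}. So every cluster monomial gives a nonzero object of $\mathcal V_k$, and every exchange relation gives a decomposition of a tensor product in $\mathcal V_k$.

We now describe the images of the Kirillov--Reshetikhin modules. Let $\mathsf Q^{(i)}_m\in R_k$ be the image of $\chi^{(i)}_m$, and let $D^{(i)}_m=\chi^{(i)}_m(t_0)$ be its quantum dimension. Define $J_i\in R_k$ as follows. If $\varpi_i^\vee$ lies in the coroot lattice, put $J_i=1$. Otherwise, $\varpi_i^\vee$ is congruent modulo this lattice to a unique minuscule coweight $\varpi_{i_0}^\vee$, and we put $J_i=\chi_{k\varpi_{i_0}}$.

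\begin{theorem}\label{kns}
The following statements hold for every $i\in I$.
\begin{enumerate}
\item[(i)] For $0\leq m\leq k_i$, the element $\mathsf Q^{(i)}_m$ is the class of a nonzero object of $\mathcal V_k$.
\item[(ii)] We have $\mathsf Q^{(i)}_{k_i}=J_i$, and $\mathsf Q^{(i)}_{k_i-m}=J_i\,\bigl(\mathsf Q^{(i)}_m\bigr)^*$ for $0\leq m\leq k_i$.
\item[(iii)] We have $\mathsf Q^{(i)}_m=0$ for $k_i<m<l_i$. The specialisation of $W^{(i)}_{k_i+1,p}$ is a negligible tilting module.
\item[(iv)] We have $\mathsf Q^{(i)}_{m+l_i}=\e((\varpi_i^\vee,\rho))\,J_i\,\mathsf Q^{(i)}_m$ for all $m\geq0$.
\item[(v)] The quantum dimensions satisfy $D^{(i)}_m=D^{(i)}_{k_i-m}>0$ for $0\leq m\leq k_i$, and
\[
1=D^{(i)}_0<D^{(i)}_1<\dots<D^{(i)}_{\lfloor k_i/2\rfloor},\qquad D^{(i)}_{k_i+1}=\dots=D^{(i)}_{l_i-1}=0.
\]
\end{enumerate}
\end{theorem}

Statement (v) is the KNS conjecture, and (i)--(iv) give the positivity and periodicity conjectured in \cite{L2}.

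\begin{proof}
The highest monomial of $W^{(i)}_{m,p}$ is supported on an interval of width $2d_i(m-1)$. This is less than $2rk$ for $m\leq k_i$, so (i) follows from Corollary \ref{cluster}. For $m=k_i+1$ the interval is still short, so (iii) follows from Theorem \ref{main}(i) and \eqref{zeros}.

By (i) and Proposition \ref{values}, we have $D^{(i)}_{k_i}=\eta_i\zeta_i(0)=1$. Thus $\mathsf Q^{(i)}_{k_i}$ is the class of an invertible simple object. By \eqref{symmetry}, its value at $t_\lambda$ is $\e((\varpi_i^\vee,\lambda))$. It therefore depends only on the class of $\varpi_i^\vee$ modulo the coroot lattice, and equals $1$ if this class is trivial. If $\varpi_i^\vee$ is minuscule, then $k_i=k$, and the tilting module has highest weight $k\varpi_i\in P_k$. It then has the Weyl module of this weight as a direct summand. Hence $\mathsf Q^{(i)}_{k_i}=J_i$ in all cases. The rest of (ii), and (iv), follow from \eqref{symmetry} and \eqref{periodic}, since $\chi^{(i^*)}_m$ is the dual of $\chi^{(i)}_m$.

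In (v), only the strict inequalities remain to be proved. For $1\leq m<k_i$, the last term of \eqref{Qsys} is positive at $t_0$, by (i). So the ratios $u_m=D^{(i)}_{m+1}/D^{(i)}_m$, for $0\leq m<k_i$, decrease strictly. By symmetry, $u_mu_{k_i-1-m}=1$. Hence $u_m>1$ for $m<\lfloor k_i/2\rfloor$.
\end{proof}

\begin{example}
Let $\g=\mathfrak{sl}_2$, so that $l=k+2$. Write $W_m$ for the class of a specialised Kirillov--Reshetikhin module of dimension $m+1$, and $Z$ for the class of the Frobenius pullback $L(Y_{1,0}Y_{1,2}\cdots Y_{1,2l-2})$. Omitting spectral parameters, the generalised exchange relation of \cite{G1} reads
\[
W_{l-1}W_{l-1}=W_{l-2}^2+Z\,W_{l-2}+1 .
\]
In $R_k$, the classes $W_{l-1}$, $W_{l-2}$ and $Z$ become $0$, $J_1$ and $-2J_1$, and the relation becomes $J_1^2=1$. The negative sign shows that the Frobenius pullback is not tilting. Its monomial is supported on an interval of width $2k+2$, so the bound in Theorem \ref{main} cannot be improved in general.
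\end{example}

\begin{example}
Let $\g$ be of type $G_2$ and $k=1$. The fusion category has one nontrivial simple object $X$, with $X\otimes X\cong\mathbf 1\oplus X$. At the short vertex we have $k_i=3$, and $\mathsf Q_0,\dots,\mathsf Q_3$ are the classes of $\mathbf 1,X,X,\mathbf 1$. The first equation of the $Q$-system is the fusion rule of $X$.
\end{example}

\begin{remark}
Let $\mathcal L$ be the Rogers dilogarithm. The identity conjectured in \cite{Ki} is
\[
\frac6{\pi^2}\sum_{i\in I}\sum_{m=1}^{k_i-1}\mathcal L\left(1-\frac{D^{(i)}_{m-1}D^{(i)}_{m+1}}{(D^{(i)}_m)^2}\right)=\frac{k\dim\g}{k+h^\vee}-n .
\]
It was proved in \cite{Nk,IIKKN} with the $D^{(i)}_m$ replaced by the positive solution of the restricted $Q$-system. By Theorem \ref{kns}, this solution is given by the quantum dimensions, so the identity holds as written.
\end{remark}

\section{The restricted $T$-system}\label{s5}

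A \emph{solution of the $T$-system of level $k$} is a family of elements $T(S)$, indexed by the $j$-segments with $|S|\leq k_i$ for $j\in i$, which satisfies \eqref{eqT} and the boundary conditions
\[
T(S)=1\qquad\text{if }|S|=0\text{ or }|S|=k_i .
\]
This is one parity component of the usual restricted $T$-system of type $\g$ \cite{KNS2}, written in terms of words as in \cite{FO,KKOP}. Translation of segments by $n$ acts on the solutions. It corresponds to the shift of the spectral parameter by $q^2$.

By Theorem \ref{kns}, the formula $T(S)=D^{(i)}_{|S|}$ gives a positive solution, which is fixed by translation. Let $E$ be the vector space of solutions over $\C[\delta]/(\delta^2)$ which reduce to it modulo $\delta$.

\begin{theorem}\label{exponents}
The characteristic polynomial of translation on $E$ is
\begin{equation}\label{mizuno}
\prod_{i\in I}\frac{X^l-1}{X^{d_i}-1}\ \prod_{\alpha\in\Phi}\left(X^{d_\alpha}-\e\left(\frac{(\rho,\alpha)}{k+h^\vee}\right)\right)^{-1}.
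\end{equation}
\end{theorem}

\begin{proof}
We first bound the dimension of $E$. For $p\in\Z$, let $\Sigma_p$ be the set of segments with $0<|S|<k_i$ which begin at the first position $\geq p$ of their vertex. The sets $\Sigma_p$ and $\Sigma_{p+1}$ differ only in their $j_p$-segments. Consider the equations \eqref{eqT} for the segments $S$ beginning at $p$. Taken in order of increasing $|S|$, they express the values on $\Sigma_{p+1}$ in terms of those on $\Sigma_p$. In order of decreasing $|S|$, they do the converse. All the required divisions are possible, since $D^{(i)}_m>0$. So an element of $E$ is determined by its values on $\Sigma_1$, and
\begin{equation}\label{bound}
\dim E\leq\sum_{i\in I}d_i(k_i-1)=nrk-|\tilde I|=nl-\dim\tilde G .
\end{equation}

Let $B$ be the space of complex sequences $b=(b_p)_{p\in\Z}$ of period $nl$. For $b\in B$, consider the parameters $a_p=D^{(i)}_1+\delta b_p$, where $j_p\in i$. By Proposition \ref{values}, the element $x=x(\mathbf a(t_0))$ has a central power $\gamma=x^l$. Thus
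\[
y_{[1,nl]}=\gamma\,(1+\delta\psi(b))
\]
for a linear map $\psi:B\to\mathrm{Lie}\,\tilde G$. If $b'_p=b_{p+n}$, then conjugating by $y_{[1,n]}\sigma$ gives
\begin{equation}\label{equivariant}
\psi(b')=\mathrm{Ad}(x)^{-1}\psi(b).
\end{equation}

Let $b\in\ker\psi$. The product of any $nl$ consecutive factors $y_p$ is then equal to $\gamma$. We claim that the minors $T(S)$ of Section \ref{s2} form an element of $E$. They satisfy \eqref{eqT} by Lemma \ref{Tsys}. Let $S$ be a $j$-segment with $k_i$ elements. It is the set of positions of $j$ in a union $\Lambda$ of $rk$ consecutive periods. Let $\Lambda_1$ be the union of the next $H$ periods. By Lemma \ref{inverse}(ii),
\[
T(S)=\Delta_j(\gamma\,y_{\Lambda_1}^{-1})=\eta_i\,\tilde\varpi_j(\gamma).
\]
This does not depend on $b$, and it equals $D^{(i)}_{k_i}=1$ for $b=0$. This proves the claim.

We obtain a linear map $\ker\psi\to E$ which commutes with translation. It is injective, because $T(\{p\})=a_p$. Since $\dim\ker\psi\geq nl-\dim\tilde G$, the bound \eqref{bound} shows that this map is an isomorphism and that $\psi$ is surjective. We thus have an exact sequence
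\[
0\longrightarrow E\longrightarrow B\longrightarrow\mathrm{Lie}\,\tilde G\longrightarrow0 .
\]
Translation has characteristic polynomial $(X^l-1)^n$ on $B$. By \eqref{equivariant}, it acts on the last term by $\mathrm{Ad}(x)^{-1}$. The characteristic polynomial of this operator is \eqref{adjoint} with $t=t_0$, by Proposition \ref{class} and the symmetry $\alpha\mapsto-\alpha$. This gives \eqref{mizuno}.
\end{proof}

\begin{remark}
Formula \eqref{mizuno} was conjectured in \cite{Mi}, and proved there in type $A_1$ at all levels and in type $A_n$ at level $2$. Mizuno states it for the $Y$-system, whose linearisation at the positive constant solution is the transpose of the one considered here.
\end{remark}

\end{document}
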